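\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\qed}{\hfill $\Box$}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\overline{M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\m}{\mathfrak{m}}
\title{Counting curves on Fano manifolds:\\ congruences and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We prove a congruence for the Gromov--Witten invariants of every Fano manifold, in every genus. Modulo a prime $p$ larger than the dimension and than $2g+1$, inserting a class $p^2$ times has the same effect, up to sign, as inserting $p$ times one coefficient of its quantum Steenrod power. The invariants are therefore eventually periodic modulo $p$. For plane curves the multiplier in this congruence is the $p$th Fourier coefficient of $\eta(3\tau)^8$, and for space curves it is that of $\eta(2\tau)^4\eta(4\tau)^4$. This explains the periods and the vanishing found experimentally by Gr\"unberg and Moree. For the plane we also obtain congruences modulo prime powers.
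\end{abstract}

\noindent Let $N_{g,d}$ be the number of irreducible plane curves of degree $d$ and geometric genus $g$ through $3d-1+g$ general points. The numbers $N_d=N_{0,d}$ are $1,1,12,620,87304,\ldots$ and are given by Kontsevich's recursion \cite{KM}. Consider also the weight 4 cusp form
$$\eta(3\tau)^8=\sum_{k\ge1}a_ke^{2\pi ik\tau},\qquad a_1=1,\ a_4=-8,\ a_7=20,\ a_{13}=-70,\ \ldots$$
We shall show that for every prime $p>\max(3,2g+1)$,
$$\begin{array}{lll}
N_{g,\,d+p(p-1)/3}\equiv a_pN_{g,d}&\pmod p&\text{if }p\equiv1\ ({\rm mod}\ 3),\quad 3d-1+g\ge p,\\[2pt]
N_{g,d}\equiv0&\pmod p&\text{if }p\equiv2\ ({\rm mod}\ 3),\quad 3d-1+g\ge p^2.
\end{array}$$
Both are special cases of Theorem \ref{main}, which holds for all Fano manifolds.

\section{Introduction}

Gr\"unberg and Moree \cite{GM} examined three enumerative sequences in search of congruences like those of modular forms. They proved many for the numbers of lines on hypersurfaces. For the $N_d$ they reported, without proof, periodicity modulo $3,7,13,19$ and eventual vanishing modulo $5,11,17,23,29$ and powers of 2 \cite[\S5.1]{GM}. The asymptotic side of their comparison is now understood in all genera \cite{GTX}. We know of no earlier explanation of the congruences.

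Our explanation uses the quantum Steenrod operations of Fukaya \cite{Fu} and Wilkins \cite{Wi}. The closest earlier result is due to Seidel \cite{Se}. He attaches a formal group to the \emph{odd} cohomology of a monotone symplectic manifold and describes its $p$th power map by one coefficient of the quantum Steenrod power. In one example he observes the coefficients of a weight 2 modular form. He also raises, and leaves aside, the insertion of even classes at moving points, which is our subject. For relations between these operations and the quantum connection see \cite{SW,Ch,Se2}. In shape, our congruences resemble the Kummer congruences for elliptic functions \cite{Ca,Ka}.

The proof lets $(\Z/p)^2$ permute $p^2$ marked points and localizes on the moduli space of curves. The choice of group comes from the classical proof of the Adem relations \cite{SE}. Permutation actions on moduli spaces of curves are used in a related way in \cite{Se,Wi,Wi2}.

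The results are stated in Section 2 and proved in Section 3. Section 4 treats space curves. The appendix constructs the equivariant Gromov--Witten classes that we need.

\section{Congruences}

Let $X$ be a closed connected symplectic manifold of dimension $2n>0$ which is \emph{monotone}: $[\omega]$ is a positive multiple of $c_1(X)$. Every Fano manifold of complex dimension $n$ is an example. Let $p$ be an odd prime, and let $\Lambda=\F_p[H_2(X;\Z)]$, with basis $q^\beta$. For $p>2g+1$ the genus $g$ Gromov--Witten invariants can be reduced modulo $p$ (\S3.1). We collect them in the finite sums
$$\langle b_1,\ldots,b_m\rangle_g=\sum_\beta\langle b_1,\ldots,b_m\rangle_{g,\beta}\,q^\beta\in\Lambda,\qquad b_i\in H^*(X;\F_p),$$
extended $\Lambda$-multilinearly. We write $c^{\times r}$ for $r$ copies of $c$.

The quantum Steenrod power of an even class $c$ is a $\Z/p$-equivariant version of its $p$th power in quantum cohomology. It is a polynomial in the generators $\theta\in H^1(B\Z/p)$ and $u\in H^2(B\Z/p)$. Let $\Phi(c)\in H^{\rm even}(X;\Lambda)$ be its coefficient of $u^{p-1}$. The precise definition is in \S3.1.

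\begin{Thm}\label{main}
Let $2g-2+m>0$, and let $p$ be an odd prime with $p>n$ and $p>2g+1$. For all $c\in H^{\rm even}(X;\F_p)$ and $b_1,\ldots,b_m\in H^*(X;\F_p)$,
$$\big\langle c^{\times p^2},b_1,\ldots,b_m\big\rangle_g+\big\langle\Phi(c)^{\times p},b_1,\ldots,b_m\big\rangle_g=0\qquad\text{in }\Lambda.$$
\end{Thm}
Note that $\Phi$ is defined in genus zero and depends neither on $g$ nor on the $b_i$.

\begin{cor}\label{per}
Under the same hypotheses, the sequence $r\mapsto\sum_\beta\langle c^{\times r},b_1,\ldots,b_m\rangle_{g,\beta}$ is eventually periodic modulo $p$. The period and the point from which it holds can be chosen to depend only on $X$ and $p$.
\end{cor}

For the plane it is convenient to index by the number of points. Put $K_g(r)=N_{g,d}$ if $r=3d-1+g$ with $d\ge1$, and $K_g(r)=0$ for all other $r$. Note that $a_p=0$ when $p\equiv2\pmod3$.

\begin{Thm}\label{plane}
The following holds for the numbers of plane curves.\\
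{\rm 1.} If $p\ge5$ is a prime and $p>2g+1$, then $K_g(r+p^2)\equiv a_pK_g(r+p)\pmod p$ for all $r\ge0$.\\
{\rm 2.} If $p\equiv1\pmod3$ is a prime, then $8N_{(p+2)/3}\equiv9a_p\not\equiv0\pmod p$.\\
{\rm 3.} For $d\ge1$ we have $N_{d+3}\equiv-dN_d\pmod3$.\\
{\rm 4.} For every prime $p\ne3$, including $p=2$, and every $g\ge0$ there is a constant $C$ such that
$$\sum_{j=0}^k\binom kj(-a_p)^{k-j}K_g\big(r+jp^2+(k-j)p\big)\equiv0\pmod{p^s}$$
whenever $r\ge3$, $s\ge1$ and $k\ge Cs$.
\end{Thm}

\begin{cor}\label{padic}
For each $g$, the sequence $N_{g,d}$ is eventually periodic modulo every integer prime to $3$. If $p\equiv2\pmod3$ is a prime, there is an $\varepsilon>0$ such that $p^{\lfloor\varepsilon d\rfloor}$ divides $N_{g,d}$ for all $d$. The $N_d$ tend to zero $p$-adically if and only if $p\equiv2\pmod3$.
\end{cor}

Here are the first cases of parts 1 and 2. The period in the last row is $p(p-1)/3$ times the order of $a_p$ modulo $p$.
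\begin{center}
\begin{tabular}{l|cccc}
$p$&7&13&19&31\\ \hline
$a_p$&20&$-70$&56&308\\
$N_{(p+2)/3}$ mod $p$&5&9&6&21\\
period in $d$&$4\cdot7$&$16\cdot13$&$12\cdot19$&$100\cdot31$
\end{tabular}
\end{center}
The factors $4,16,12$ are the shifts recorded in \cite{GM}. For $p=5$, part 1 gives their observation that $5\mid N_d$ for $d>8$. Part 3 gives their pattern modulo 3.

\section{Proofs of the theorems}

\subsection{Some generalities}

Cohomology has coefficients in $\F_p$ or $\Lambda$. The cohomology of an orbifold is that of its classifying space.

Let $H\subset G$ be finite groups and $Y$ an $H$-space. Steenrod's external power gives the \emph{norm}
$${\cal N}_H^G:H^{\rm even}_H(Y)\longrightarrow H^{\rm even}_G({\rm Map}_H(G,Y)),$$
see \cite{SE,Ev}. It is natural, multiplicative and transitive. It sends the Thom class of a complex bundle to that of the induced bundle, and so commutes with Gysin maps. If $H$ is normal of odd prime index $p$, it is additive up to transfers from $H$ and sends $q^\beta$ to $q^{p\beta}$. In that case it is also defined on odd classes, and is multiplicative up to sign. We write $c^{\otimes G}={\cal N}_1^G(c)$.

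The following is proved in the appendix.

\begin{prop}\label{classes}
For a finite group $G$ acting on a finite set $S$ with $2g-2+|S|>0$ there is a class
$$\Omega_{g,S}=\sum_{c_1(\beta)\ge0}q^\beta\Omega_{g,S,\beta}\in H_G^*(\M_{g,S}\times X^S;\Lambda),$$
with $\Omega_{g,S,\beta}$ of degree $2n(|S|+g-1)-2c_1(\beta)$, having the following properties.\\
{\rm(a)} It is natural in $G$. For $G=1$ it is the Gromov--Witten class modulo $p$.\\
{\rm(b)} Let $G$ act on a stable graph of type $(g,S)$ without reversing an edge. Form the product of the classes ${\cal N}_{G_v}^G(\Omega_{g_v,S_v})$, with one vertex $v$ from each orbit. Restrict it to the diagonals belonging to the edges, and integrate over these diagonals. The result is the pull-back of $\Omega_{g,S}$ by the gluing map.
\end{prop}
For $\gamma\in H_G^*(X^S)$ put $\Omega(\gamma)=\int_{X^S}\Omega_{g,S}\,\gamma\in H^*_G(\M_{g,S})$.

An automorphism of prime order of a stable pointed curve of genus $g$ has order at most $2g+1$. So for $p>2g+1$ we can integrate classes modulo $p$ over $\M_{g,m}$.

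Now let $G$ be an elementary abelian $p$-group, acting on $[m]\sqcup G$ by translation on $G$ and trivially on $[m]=\{1,\ldots,m\}$. The forgetful map $\pi:\M_{g,[m]\sqcup G}\to\M_{g,m}$ is representable and $G$-invariant. We replace the base by a closed manifold approximating it, as in the appendix. Then $\pi$ is an invariant complex-oriented map of closed manifolds, and the localization theorem \cite{AP} gives
$$\pi_*\alpha=\sum_F\pi_*\big(\alpha|_F/e(\nu_F)\big)$$
after inverting the Chern classes of the non-trivial characters of $G$. Here $F$ runs over the fixed components, with normal bundles $\nu_F$. We compute modulo the ideal generated by $H^1(BG)$, so that $H^*(BG)$ becomes a polynomial ring.

Let $C$ be a group of order $p$, and $\chi:C\to\C^*$ a non-trivial character. Let $A_1$ be $\P^1$ marked at the points $\chi(t)$, $t\in C$, and at $\infty$. Let $A_2$ be the same curve marked also at $0$. Both are fixed points of $C$. Let $u\in H^2(BC)$ be the Chern class of the tangent line at $\infty$, so that the tangent line at $0$ has class $-u$. Restrict $\Omega$ to $A_1$ or $A_2$, multiply by $c^{\otimes C}$ and integrate over $X^C$. This gives
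$$Q(c)\in H^*_C(X;\Lambda),\qquad T(c)\in H_C^*(X\times X;\Lambda).$$
The first is the quantum Steenrod power. We also regard the second as an operator, with input at $0$ and output at $\infty$. Modulo $\theta$, write
$$Q(c)=\sum_jQ_j(c)u^j,\qquad T(c)=\sum_jT_j(c)u^j,\qquad \Phi(c)=Q_{p-1}(c).$$
The coefficients do not depend on $\chi$, since all pairs $(C,\chi)$ are isomorphic.

Infinitesimal motions of the $p$ points form the regular representation of $C$. For $A_2$ we divide by the vector field $z\partial_z$, of weight $0$. For $A_1$ we divide also by $\partial_z$, of weight $-u$. The tangent spaces to the moduli spaces thus have weights
\begin{equation}\label{weights}
u,2u,\ldots,(p-2)u\ \text{ at }A_1,\qquad u,2u,\ldots,(p-1)u\ \text{ at }A_2.
\end{equation}
By Wilson's theorem their Euler classes are $u^{p-2}$ and $-u^{p-1}$.

\subsection{The invariants of $X$ modulo primes}

We fix $g,m,p$ as in Theorem \ref{main} and write $b$ for $b_1,\ldots,b_m$.

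Let $G=(\Z/p)^2$, let $H\subset G$ have order $p$, and let $\chi$ be a non-trivial character of $H$. There is a $G$-equivariant embedding
$$\iota_{H,\chi}:\M_{g,[m]\sqcup G/H}\longrightarrow\M_{g,[m]\sqcup G}.$$
It attaches a copy of $A_1$, by its point $\infty$, at each point labelled by a coset $t_0+H$. On this copy the label $t_0+h$ is placed at $\chi(h)$. The result does not depend on the choice of $t_0$.

\begin{lem}\label{fixed}
{\rm 1.} The fixed points of $C$ in $\M_{g,[m]\sqcup C}$ are of three disjoint types: $A_1$ attached at the last marked point of a curve in $\M_{g,m+1}$; $A_2$ inserted at a marked point of a curve in $\M_{g,m}$; $A_2$ inserted at a node of such a curve.\\
{\rm 2.} The fixed locus of $G$ in $\M_{g,[m]\sqcup G}$ is the disjoint union, over the $p^2-1$ pairs $(H,\chi)$, of the images under $\iota_{H,\chi}$ of the fixed locus of $G/H$.
\end{lem}
{\it Proof}. At a fixed point, the group acts on the curve, translating the points labelled by the group and inducing the identity on the stabilization in $\M_{g,m}$. These labelled points therefore have a single image in the stabilization. Its preimage is an invariant tree of rational curves.

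Enter this tree at a point where it meets the rest of the curve, and follow the path to a labelled point. Let $P$ be the last invariant component on the path. The group acts non-trivially on $P$ and fixes the point of entry. So it acts by rotations through a quotient of order $p$. Call the kernel $H$.

The labelled points are distributed over $p$ branches, attached along one free orbit in $P$. Each branch contains $|H|$ of them and no other marked point. By stability, any further special point of $P$ is one of the two fixed points of the rotation.

If $H=1$, each branch is a single point, and $P$ is $A_1$ or $A_2$. Removing or contracting $P$ gives part 1. If $|H|=p$, the same argument shows that each branch is $A_1$, for one character $\chi$ of $H$. This gives part 2. \qed\\

For an even class $c$ with coefficients in $\Lambda$ and a generator $w\in H^2(BC)$, put
$$I(c;w)=\int_{\M_{g,[m]\sqcup C}}\Omega(c^{\otimes C},b)\in\Lambda[w].$$
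Its constant term is $\langle c^{\times p},b\rangle_g$. It is invariant under ${\rm Aut}(C)$, so it is a polynomial in $w^{p-1}$.

Smoothing a node at $\infty$ or at $0$ contributes a normal line with Chern class $u-\psi$ or $-u-\psi'$. Here $\psi,\psi'$ are the cotangent classes on the opposite branches. Hence Lemma \ref{fixed}, Proposition \ref{classes}(b) and (\ref{weights}) give
\begin{equation}\label{loc}
\begin{split}
I(c;w)=\sum_\chi\bigg(&\int_{\M_{g,m+1}}\frac{\Omega(b,Q(c))}{u^{p-2}(u-\psi_{m+1})}
-\sum_{i=1}^m\int_{\M_{g,m}}\frac{\Omega(b_1,\ldots,T(c)b_i,\ldots,b_m)}{u^{p-1}(u-\psi_i)}\\
&+\frac12\sum_\Gamma\int_{\M_\Gamma}\frac{\Omega_\Gamma(b,T(c))}{u^{p-1}(u-\psi)(u+\psi')}\bigg).
\end{split}
\end{equation}
As $\chi$ varies, $u$ runs over the non-zero multiples of $w$. The last sum is over stable graphs $\Gamma$ with a single oriented edge. The class $\Omega_\Gamma$ is the product of the vertex classes, with $T(c)$ inserted at the two half-edges. Note that $u$ enters the numerators only through $Q(c)$ and $T(c)$.

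\begin{lem}\label{bound}
The degree of $I(c;w)$ in $w$ is less than $p(p-1)$.
\end{lem}
{\it Proof}. Transfers integrate to zero, so $I(c;w)$ is additive in $c$. Also $I(q^\beta c;w)=q^{p\beta}I(c;w)$. We may thus assume that $c\in H^{2k}(X;\F_p)$, with $k\le n$.

The coefficients of $q^\beta$ in $Q(c)$ and $T(c)$ have total degrees $2(pk-c_1(\beta))$ and $2(pk+n-c_1(\beta))$. Since $c_1(\beta)\ge0$, their degrees in $u$ are at most $pk$ and $pk+n$. By (\ref{loc}), and as $n\le p-1$,
$$\deg_wI(c;w)\le pk+n-p\le p(p-2)+p-1<p(p-1).$$
This proves the lemma. \qed\\

\noindent{\it Proof of Theorem} \ref{main}. Let $G=(\Z/p)^2$ and
$$J=\int_{\M_{g,[m]\sqcup G}}\Omega(c^{\otimes G},b).$$
This is a polynomial in two variables over $\Lambda$, with constant term $\langle c^{\times p^2},b\rangle_g$. We compute it by localization.

Fix a pair $(H,\chi)$. Let $w\in H^2(BG)$ come from a generator of $H^2(B(G/H))$. Let $\tilde u$ be the Chern class of a character of $G$ whose restriction to $H$ is the class $u$ determined by $\chi$. Put
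$$y={\cal N}_H^G(u)=\prod_{i\in\F_p}(\tilde u+iw)=\tilde u^p-w^{p-1}\tilde u .$$
The representation induced from the character of weight $ju$ has Euler class $jy$.

Let $F$ be a fixed component of $G/H$. Along $F$, the points labelled by $G/H$ lie on a rigid component, and $z\partial_z$ trivializes their tangent lines. So on $F$ the normal bundle of $\iota_{H,\chi}$ is induced from a representation of $H$. This representation is the sum of the tangent space at $A_1$ and the line of weight $u$ that smooths the node. By (\ref{weights}), the Euler class of the normal bundle is $(p-2)!\,y^{p-1}=y^{p-1}$.

Next, $c^{\otimes G}={\cal N}_H^G(c^{\otimes H})$. Proposition \ref{classes}(b) therefore gives
$$\iota_{H,\chi}^*\,\Omega(c^{\otimes G},b)=\Omega\big({\cal N}_H^G(Q(c)),b\big).$$
In expanding this norm we may ignore transfers from $H$, because they are annihilated by $w$. We may also ignore the part of $Q(c)$ divisible by $\theta$, because ${\cal N}_H^G(\theta)$ is an odd class of $BG$. What remains is $\sum_jy^jQ_j(c)^{\otimes G/H}$.

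The sum over $F$ is now the localization formula for $G/H$. By Lemma \ref{fixed} we obtain
\begin{equation}\label{key}
J=\sum_{(H,\chi)}\ \sum_{j\ge0}y^{\,j-(p-1)}\,I\big(Q_j(c);w\big).
\end{equation}

We compare the homogeneous parts of degree zero. The right side is a combination of terms $y^{j-(p-1)}w^{k(p-1)}$, and $0\le k<p$ by Lemma \ref{bound}. As $y$ has degree $p$, such a term has degree zero only if
$$k(p-1)=p(p-1-j).$$
Then $p\mid k$, so $k=0$ and $j=p-1$. Each of the $p^2-1$ pairs $(H,\chi)$ thus contributes $I(\Phi(c);0)=\langle\Phi(c)^{\times p},b\rangle_g$. Since $p^2-1\equiv-1\pmod p$, the theorem follows. \qed\\

\noindent{\it Proof of Corollary} \ref{per}. Set every $q^\beta$ equal to 1. Then $\varphi=-\Phi$ maps the finite set $H^{\rm even}(X;\F_p)$ to itself, so $\varphi^{k+l}=\varphi^k$ for some $k,l\ge1$. In the presence of three further insertions, Theorem \ref{main} replaces $c^{\times p^2}$ by $\varphi(c)^{\times p}$. By iteration it replaces $c^{\times p^{k+1}}$ by $\varphi^k(c)^{\times p}$. Hence $p^{k+l+1}-p^{k+1}$ is a period for $r\ge p^{k+1}+3$. \qed

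\subsection{The numbers $N_{g,d}$ modulo primes}

Let $\xi$ be the hyperplane class of $\P^n$ and $\pt=\xi^n$. Write $[\ldots]_{h^{-1}}$ for the coefficient of $h^{-1}$ in the expansion at $h=\infty$. We use the compactification of the space of maps by tuples of polynomials, as in \cite{Gi1}.

\begin{lem}\label{res}
Let $0\le l,l'\le n$. The coefficient of $q^d$ in $\int_{\P^n}\xi^l\cdot T(\pt)\xi^{l'}$ is
$$\bigg[\frac{(h^p-u^{p-1}h)^n\,h^l\,(h-du)^{l'}}{\prod_{i=0}^d(h-iu)^{n+1}}\bigg]_{h^{-1}}.$$
With $l'=0$, this is also the coefficient of $q^d$ in $\int_{\P^n}\xi^l\cdot Q(\pt)$.
\end{lem}
{\it Proof}. All holomorphic maps $\P^1\to\P^n$ are regular, so no perturbation is needed to define $Q$ and $T$. The maps of degree $d$ form an open subset $U$ of $\P(V)$, where $V=H^0({\cal O}(d))^{n+1}$. Let $C$ act on ${\cal O}(d)$ trivially in the fibre at $\infty$. Then $V$ has weights $-iu$, $0\le i\le d$, each with multiplicity $n+1$. The fibre at $0$ has weight $-du$.

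The inserted class is the Euler class of $\bigoplus_x{\rm ev}_x^*{\cal O}(1)^{\oplus k_x}$, where $x$ runs over the marked points and $k_x\le n$. This bundle extends to $\P(V)$ as $\bigoplus_x({\cal O}(1)\otimes{\cal O}(d)_x)^{\oplus k_x}$. With $h=c_1({\cal O}(1))$, the Euler class of the extension is the numerator above. The stated expression is its equivariant integral over $\P(V)$.

It remains to see that the boundary does not contribute. Both integrals are multiples of the same power $u^j$, and we may assume $j\ge0$. For each $x$ choose $k_x$ generic linear forms on $\C^{n+1}$, depending equivariantly on a point of $S^{2j+1}$. They cut out a subset of $(\P(V)\times S^{2j+1})/C$ of expected real dimension 1.

Tuples that vanish at exactly $s\ge1$ marked points have complex codimension at least $(n+1)s$, and escape at most $ns$ of the conditions. Tuples whose common zeros are all elsewhere have positive complex codimension and escape none. So the subset lies in $U$. It also avoids the limit set of the evaluation map, which has real codimension at least 2. Thus the same closed 1-manifold computes both integrals, by its homology class in $S^{2j+1}/C$. \qed\\

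Write $p(n-1)+1=(n+1)e+\kappa$ with $0\le\kappa\le n$. Then $e<p$, and for degree reasons
$$\Phi(\pt)=\gamma\,q^e\xi^\kappa,\qquad\gamma\in\F_p.$$
Put $u=1$ in Lemma \ref{res}. As $h^p-h$ has a simple zero with derivative $-1$ at each element of $\F_p$, all poles are simple. Summing the residues gives
\begin{equation}\label{gam}
\gamma=(-1)^n\sum_{i=0}^e\frac{i^{\,n-\kappa}}{\big((-1)^{e-i}\,i!\,(e-i)!\big)^{n+1}}\qquad(0^0=1).
\end{equation}

\begin{lem}\label{eta}
If $n=2$ and $p\equiv1\pmod3$, then $\Phi(\pt)=-a_pq^{(p-1)/3}\pt$, and $p\nmid a_p$.
\end{lem}
{\it Proof}. Here $\kappa=2$ and $e=(p-1)/3=2f$ is even. By (\ref{gam}) and Dixon's identity,
$$e!^3\,\gamma=\sum_i(-1)^i\binom{2f}i^3=(-1)^f\frac{(3f)!}{f!^3}.$$
Since $3f\equiv-1/2$, we have $\binom{2f}f\equiv(-4)^f\binom{3f}f$. This says that $e!^2\equiv(-4)^ff!\,(3f)!$. Cube it, and use $4^{3f}\equiv1$ and $(3f)!^4\equiv1$. We find $(-1)^f(3f)!/f!^3\equiv e!^{-6}$. Hence $\gamma=e!^{-9}$.

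Write $4p=L^2+27M^2$ with $L\equiv1\pmod3$. The form $\eta(3\tau)^8$ has complex multiplication by $\Q(\sqrt{-3})$, and $a_p=-L^3+3pL$ \cite{Ser}. Jacobi's congruence states that $\binom{2e}e\equiv-L\pmod p$ \cite[Ch.~9]{BEW}. By Wilson's theorem $(2e)!\,e!\equiv-1$, so $\binom{2e}e\equiv-e!^{-3}$. Thus $a_p\equiv-e!^{-9}=-\gamma$. \qed\\

\noindent{\it Proof of Theorem} \ref{plane}, parts 1--3. The $N_{g,d}$ are the Gromov--Witten invariants of $\P^2$ with point insertions \cite{Va}.

Part 1. If $p\equiv2\pmod3$, then $\kappa=0$. So $\Phi(\pt)$ is a multiple of the unit, and $\langle\Phi(\pt)^{\times p},b\rangle_g=0$ by the fundamental class axiom. Together with Lemma \ref{eta}, this turns Theorem \ref{main} into
\begin{equation}\label{p2}
\langle\pt^{\times p^2},b\rangle_g=a_p\langle\pt^{\times p},b\rangle_g\qquad(q=1)
\end{equation}
for both classes of primes. Take $b=\pt^{\times r}$. This proves the claim when $2g-2+r>0$. In the remaining cases both sides vanish, unless $g=0$ and $r=1$. There we take $b=(\pt,\xi,\xi)$ and use the divisor axiom. The degrees that occur are $\equiv2/3\pmod p$, so the resulting factors cancel.

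Part 2. Keep the notation of Lemma \ref{eta}. The residues $\rho_i=(-1)^{e-i}(i!\,(e-i)!)^{-3}$ have sum $\gamma$, and $\rho_{e-i}=\rho_i$. Hence $\sum i\rho_i=e\gamma/2=-\gamma/6$ and $\sum(i-e)\rho_i=\gamma/6$. By Lemma \ref{res},
$$Q_p(\pt)=-\frac\gamma6\,q^e\xi,\qquad T_p(\pt)\xi=\frac\gamma6\,q^e\pt,\qquad T_p(\pt)\pt=0 .$$
The last formula involves the sum $\sum_i(-1)^{d-i}i^2(d-i)^2(i!\,(d-i)!)^{-3}$ with $d=e+1$. It vanishes by the symmetry $i\mapsto d-i$, since $d$ is odd.

Take the constant term of (\ref{loc}) with $g=0$, $c=\pt$ and $b=(\pt,\xi,\xi)$. There are no graphs $\Gamma$. Writing $*$ for the quantum product, we get
\begin{align*}
(e+1)^2N_{e+1}q^{e+1}&=-\Big(\langle\Phi(\pt),\pt,\xi,\xi\rangle_0+\int_{\P^2}Q_p(\pt)*\pt*\xi*\xi-2\langle\pt,T_p(\pt)\xi,\xi\rangle_0\Big)\\
&=-\Big(\gamma-\frac\gamma6-\frac\gamma3\Big)q^{e+1}.
\end{align*}
As $e+1\equiv2/3$ and $\gamma=-a_p$, this is the claim.

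Part 3. For $p=3$ we have $e=\kappa=1$, and (\ref{gam}) gives $\Phi(\pt)=q\xi$. Apply Theorem \ref{main} with $b=\pt^{\times(3d-1)}$, adding one insertion $\xi$ if $d=1$. This gives $N_{d+3}\equiv-d^3N_d\equiv-dN_d\pmod3$. \qed

\subsection{The numbers $N_{g,d}$ modulo prime powers}

In this subsection $p$ is any prime other than 3. Let
$$\Psi(s,t)=\sum_{d\ge1}N_d\,e^{ds}\frac{t^{3d-1}}{(3d-1)!}.$$
Let $x,y,z$ stand for $\Psi_{sss},\Psi_{sst},\Psi_{stt}$ at $s=0$. At $t=0$ they equal $0,0,1$. Kontsevich's recursion says that $\Psi_{ttt}=f_0$ at $s=0$, where $f_0=y^2-xz$. Differentiating $3\Psi_s=t\Psi_t+\Psi$ gives, with $D=d/dt$,
\begin{equation}\label{ode}
3Dx=t\,Dy+2y,\qquad3Dy=t\,Dz+3z,\qquad3Dz=t\,Df_0+4f_0 .
\end{equation}
This is a linear system for $Dx,Dy,Dz$ with determinant $27+9tx-6t^2y+t^3z$.

Now regard $t,x,y,z$ as independent variables. Let $O$ be the ring of integers of the unramified field $\Q_p(\sqrt{-3})$, and put
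$$A=O[[t,x,y,z-1]],\qquad\m=(t,x,y,z-1).$$
Write $f(0)$ for $f$ modulo $\m$. The determinant is a unit of $A$. So (\ref{ode}) and $Dt=1$ define a continuous $O$-derivation $D$ of $A$. Substituting the series $x(t),y(t),z(t)$ turns $D$ into $d/dt$.

\begin{lem}\label{fg}
For every $g$ there is an $f_g\in A[1/p]$ with $(D^rf_g)(0)=K_g(r+3)$ for all $r\ge0$.
\end{lem}
{\it Proof}. We already have $f_0$. The big quantum product at $t\cdot\pt$ is
$$\xi*\xi=\pt+x\xi+y,\qquad\xi*\pt=y\xi+z,\qquad\pt*\pt=z\xi+f_0,$$
so it is defined over $A$. Modulo $\m$, multiplication by the Euler class $3\xi-t\cdot\pt$ has the cube roots of 27 as eigenvalues. These are distinct modulo $p$. By Hensel's lemma the eigenvalues and the idempotents are defined over $A$. The differences of the eigenvalues and the norms of the idempotents are units.

The Givental--Teleman formula \cite{Gi2,Te} expresses the series $\sum_rK_g(r+3)t^r/r!$ as a finite sum over graphs. This sum is a polynomial over $\Q$ in the coordinates of the idempotents, their norms and inverse norms, and finitely many coefficients of the $R$-matrix. The homogeneity recursion that determines $R$ divides only by integers and by differences of eigenvalues. So the sum comes from an element of $A[1/p]$. \qed\\

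Put $V=D^{p^2}-a_pD^p$.

\begin{lem}\label{nil}
Some power $W$ of $V$ is a derivation modulo $p$ and satisfies $W(A)\subset\m+pA$ and $W(\m)\subset\m^2+pA$.
\end{lem}
{\it Proof}. Let $V_1=V$ if $p\ge5$, and $V_1=V^4=D^{16}$ if $p=2$. We work modulo $p$, where $V_1$ is a derivation.

First, $V_1(A)\subset\m$. For $p\ge5$ we have $Vt=0$. The values $Vx(0),Vy(0),Vz(0)$ vanish by (\ref{p2}), with $b=(\xi,\xi,\xi)$, $(\xi,\xi,\pt)$ and $(\xi,\pt,\pt)$. For $p=2$ the derivation $D^8$ already maps $A$ into $\m$, since $D^8t=0$, $D^8x(0)=27\cdot12$ and $D^8y(0)=D^8z(0)=0$.

Give $t,x,y,z$ the degrees $-1,1,2,3$. By (\ref{ode}), $D$ has degree 1. So $[E,D]=D$, where $E=-t\partial_t+x\partial_x+2y\partial_y+3z\partial_z$. Hence $E$ commutes with $V_1$ modulo $p$. Degrees modulo 3 are well defined on $A$, and $V_1$ raises them by 1. It therefore acts on $\m/\m^2$ by maps between the spans
$$\langle z-1\rangle\longrightarrow\langle x\rangle\longrightarrow\langle t,y\rangle\longrightarrow\langle z-1\rangle .$$
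The last map is zero. Indeed, let $f$ be $t$ or $y$, and let $V_1f\equiv\lambda(z-1)$ modulo $\m^2$. Then $3\lambda=(EV_1f)(0)=(V_1Ef)(0)=0$.

Thus $V_1^3(\m)\subset\m^2$, and $W=V_1^{p^2}$ has the required properties. \qed\\

\noindent{\it Proof of Theorem} \ref{plane}, part 4. Let $h$ be the degree of $W$ as a polynomial in $D$. Put $\m^j=A$ for $j\le0$. Then $W(\m^j)\subset\m^{j-h}$. By Lemma \ref{nil}, also $W(\m^j)\subset\m^{j+1}+pA$ for $j\ge0$. Since $A/\m^{j-h}$ has no $p$-torsion, the two inclusions give
$$W(\m^j)\subset\m^{j+1}+p\,\m^{j-h}.$$
So $W$ maps the ideal $\sum_{(h+1)i+j\ge k}p^i\m^j$ into the corresponding ideal for $k+1$. It follows that $(W^kf)(0)$ is divisible by $p^{\lceil k/(h+1)\rceil}$ for every $f\in A$.

The sum in the theorem equals $(V^kD^{r-3}f_g)(0)$. As $W$ is a fixed power of $V$ and $f_g$ has a fixed denominator, the result follows. \qed\\

\noindent{\it Proof of Corollary} \ref{padic}. Part 4 gives a monic linear recurrence modulo each $p^s$ with $p\ne3$, and hence eventual periodicity. If $a_p=0$, it says that $p^{\lfloor k/C\rfloor}$ divides $K_g(r+kp^2)$, which gives the second claim. If $p\equiv1\pmod3$, parts 1 and 2 give infinitely many $N_d$ prime to $p$. For $p=3$, part 3 shows that $N_{3j+2}\equiv1\pmod3$ for all $j$. \qed

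\section{Comparison with the numbers of space curves}

Let $R_d(k)$ be the number of rational curves of degree $d$ in $\P^3$ through $k$ general points and meeting $4d-2k$ general lines. Put
$$\eta(2\tau)^4\eta(4\tau)^4=\sum_{k\ge1}a'_ke^{2\pi ik\tau}.$$

\begin{Thm}
If $p\ge5$ is a prime and $p\le k\le2d$, then
$$R_{d+p(p-1)/2}(k+p^2-p)\equiv a'_p\,R_d(k)\pmod p .$$
\end{Thm}
{\it Proof}. In (\ref{gam}) we now have $n=\kappa=3$ and $e=(p-1)/2$. Modulo $p$ we have $e!^4\equiv1$ and $\binom{e+i}i\equiv(-1)^i\binom ei$. Hence
$$-\gamma\equiv\sum_i\binom ei^4\equiv\sum_i\binom ei^2\binom{e+i}i^2\pmod p.$$
The last sum is the $e$th Ap\'ery number. Beukers \cite{Be} proved that it is congruent to $a'_p$ modulo $p$. So $\Phi(\pt)=-a'_pq^e\pt$.

Apply Theorem \ref{main}, with $b$ consisting of $k-p$ points and $4d-2k$ lines. If these are fewer than three insertions, then $2d=p+1$. In that case $p\nmid d$, and we add two hyperplane classes. \qed

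\section{Conclusion}

The regularities noticed in \cite{GM} come from a congruence that all Fano manifolds satisfy in all genera. For the plane and for space, its multiplier is a Fourier coefficient of a cusp form. In this sense the link with modularity that Gr\"unberg and Moree hoped for does exist.

Some questions remain open. For general $X$ we have not treated prime powers, or the primes excluded in Theorem \ref{main}. We have not determined the best $\varepsilon$ in Corollary \ref{padic}. In particular, we do not obtain the exact thresholds suggested in \cite{GM} for divisibility by $2^l$ and by 25. It would also be interesting to identify the numbers (\ref{gam}) for $n\ge4$.

\vskip1cm
\centerline{\bf APPENDIX}
\centerline{\bf Equivariant Gromov--Witten classes}
\vskip.5cm

\noindent We prove Proposition \ref{classes} by carrying out the construction of Ruan and Tian \cite{RT1,RT2} in families. The analytic input is the usual transversality, compactness and gluing theory for the perturbed Cauchy--Riemann equation \cite{RT1,RT2,MS}. For perturbations supported away from the nodes see also \cite{Zi}.

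\medskip\noindent{\bf Families.} Let $\cal M$ be the orbifold $[\M_{g,S}/G]$, or a finite quotient of a product of such moduli spaces. In the second case the curves are disconnected. By means of its frame bundle, $\cal M$ is the quotient of a closed manifold by a compact Lie group. So there are submersions $B\to\cal M$ from closed manifolds which are as highly connected as we wish. More generally, we allow any closed manifold $B$ with a map to $\cal M$ transverse to the strata given by topological type.

Such a $B$ carries a family of stable curves $\Sigma_b$ and a bundle $Y\to B$ with fibre $X^S$. It suffices to construct classes in $H^*(Y;\Z)$ that are compatible with pull-back in $B$.

Fix a generic compatible almost complex structure $J$ on $X$. Choose a small inhomogeneous term $\nu$ on the family, supported away from the nodes and marked points. Let $Z$ be the space of pairs $(b,f)$, where $f:\Sigma_b\to X$ has class $\beta$ and satisfies $\bar\partial_Jf=\nu_b$ on every component. For small $\nu$, the energy identity and monotonicity show that $Z$ is empty if $c_1(\beta)<0$.

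Since $B$ is a manifold, $\nu$ can be varied freely on every component. So for generic $\nu$ the following hold.

(i) Over each stratum of $B$, the space $Z$ is a manifold of the expected dimension, oriented relative to $B$. Any prescribed countable collection of incidence conditions at the special points is transverse.

(ii) By the gluing theorem, $Z$ is locally the product of such a stratum with one disc for each node. The coordinates on the discs are the smoothing parameters.

(iii) The limit set of ${\rm ev}:Z\to Y$ lies in a compact set $L$ covered by countably many smooth images of manifolds of dimension at most $\dim Z-2$. The corresponding bound holds over each stratum of $B$.

To see (iii), note that a Gromov limit is a solution on some $\Sigma_b$ with trees of $J$-holomorphic spheres attached. Every non-constant sphere has positive Chern number. Delete the trees attached at ordinary points. Each deletion lowers the dimension by at least 2. Replace each tree at a marked point or node by a simple chain with the same end points, or delete it if these coincide. The pairs of end points of simple chains of total Chern number $k$ have dimension at most $2(n+k-1)$ in $X\times X$ \cite[Ch.~6]{MS}, against $2n$ for the diagonal. Meanwhile the perturbed part loses at least $2k$ dimensions. By (i), the total again drops by at least 2.

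\medskip\noindent{\bf The class.} Put $r=\dim Y-\dim Z=2n(|S|+g-1)-2c_1(\beta)$. Over $Y\setminus L$ the map ev is proper and oriented, so it defines a class in $H^r(Y\setminus L;\Z)$. As $L$ has codimension at least $r+2$, this class extends uniquely to a class $\Omega_\beta$ on $Y$ supported on the compact set $K={\rm ev}(Z)\cup L$. By Gromov compactness only finitely many $\beta$ with $r\ge0$ occur.

The same construction over $B\times[0,1]$ shows that $\Omega_\beta$ is independent of $J$ and $\nu$. It is compatible with pull-back by a projection $B'\times B\to B$, since we can pull back $\nu$. It is compatible with restriction to a submanifold transverse to the strata, since we can choose $\nu$ generic for both. Factoring a map through its graph gives compatibility with all pull-backs, and hence naturality in $G$. For $G=1$ we recover the Ruan--Tian classes. These agree with the classes defined by virtual techniques \cite[Theorem 6.3]{Hi}; for the comparison with algebraic geometry see \cite{Si}. This proves (a).

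\medskip\noindent{\bf Splitting.} Let $B\to\cal M$ be a submersion, and let $B_\Gamma\to B$ be the pull-back of the gluing map of a graph $\Gamma$ with $G$-action. This is an immersion, whose normal coordinates are the smoothing parameters of the edges. By (ii), $Z\to B$ is topologically transverse to it. By (iii), the pull-back of $\Omega_\beta$ is therefore represented by $Z\times_BB_\Gamma$. This is the space of solutions on the curves cut open at the edges, with equal values at the two ends of each edge. By (i), it is the transverse intersection of the moduli space of the disconnected family with the diagonals.

It remains to identify the class of a disconnected family. Distinct orbits of vertices give a product, by taking a product of bases and of inhomogeneous terms. For one orbit of $k$ vertices, the action of $G$ factors through the wreath product of $G_v$ with the symmetric group $S_k$. By naturality it suffices to treat this wreath product.

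Take the base $(B_v^k\times E)/S_k$, where $B_v$ approximates $[\M_{g_v,S_v}/G_v]$ and $E$ is a highly connected closed manifold with a free $S_k$-action. Use the same generic inhomogeneous term on all $k$ factors. Summed over the classes $\beta$, the moduli space is $(Z_v^k\times E)/S_k$, and it is regular.

The external power of a Thom class is the Thom class of the $k$-fold sum. Hence the class of this moduli space agrees with the external power of $\Omega_{g_v,S_v}$ away from the limit sets. Both classes are supported on products of the sets $K$. In each such product the locus where some factor lies in $L$ has codimension at least 2, so the two classes are equal. The restriction of the external power to $G$ is by definition ${\cal N}_{G_v}^G(\Omega_{g_v,S_v})$. This proves (b). \qed

\end{document}
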